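\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pd}{\mathcal{P}_d}
\newcommand{\Dg}{\Delta_\gamma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp inequalities for Gaussian polynomials]{Sharp inequalities for Gaussian polynomials via one-dimensional symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2001 Carbery and Wright proved that a polynomial of degree $d$ with unit $L^2$ norm is smaller than $\eps$ in modulus on a set of Gaussian measure at most $Cd\,\eps^{1/d}$. We replace the factor $d$ with $\sqrt d$, which is the optimal order. We also prove that $\|f\|_q\le(2q/p-1)^{d/2}\|f\|_p$ for all $0<p<q<\infty$, and that this base is optimal. Both results hold in every dimension and in the Wiener space. They follow from a symmetry argument for the Ornstein-Uhlenbeck operator, which reduces them to one variable. The same argument proves the Gaussian analog of Rayleigh's conjecture for the clamped plate.
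\end{abstract}

\maketitle

\section{Introduction}

A well known theorem of Carbery and Wright \cite{CW} states that every nonzero polynomial $f$ on $\R^n$ of degree at most $d$ satisfies
\begin{equation}\label{cw}
\gamma\big(\{|f|\le\eps\|f\|_2\}\big)\le C\,d\,\eps^{1/d}\qquad\text{for all }\eps>0,
\end{equation}
where $\gamma$ is the standard Gaussian measure, the norm is that of $L^2(\gamma)$, and $C$ is an absolute constant. This is the basic anti-concentration estimate for Gaussian polynomials, and it enters for instance the invariance principle of \cite{MOO}. See \cite{Bou,NSV} for related results. The inequality holds for all log-concave probability measures, and in that class the factor $d$ is optimal. For the Gaussian measure, the monomial $x_1^d$ only shows that a factor of order $\sqrt d$ is needed. As far as we know, the correct order has remained undetermined.

A companion problem is to find the smallest $\kappa=\kappa(p,q)$ such that
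\begin{equation}\label{base}
\|f\|_q\le\kappa^d\,\|f\|_p
\end{equation}
for all $n$, $d$ and $f$, where $0<p<q<\infty$. For $p=2$, Nelson's hypercontractivity theorem gives the optimal value $\kappa=\sqrt{q-1}$ (see \cite{J,LC}). For $p\ne2$ the usual arguments lose. In the case $(p,q)=(1,2)$, interpolation gives $\kappa\le e$. On the discrete cube, whose inequalities imply the Gaussian ones, Eskenazis and Ivanisvili \cite{EI} lowered the base to $2.69\ldots$, and Ivanisvili and Xie \cite{IX} placed it between $\sqrt3$ and $2.41$. Better bounds hold on a single Wiener chaos \cite{LC}, but they do not apply to general polynomials.

In this paper we solve both problems for the Gaussian measure.

\begin{theorem}\label{mainfinite}
Let $n,d\ge1$, and let $f$ be a nonzero polynomial on $\R^n$ of degree at most $d$. Then
\begin{equation}\label{small}
\gamma\big(\{|f|\le\eps\|f\|_2\}\big)\le 2e\,\sqrt{d+1}\;\eps^{1/d}\qquad\text{for all }\eps>0,
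\end{equation}
and
\begin{equation}\label{moment}
\|f\|_q\le\Big(\frac{2q}{p}-1\Big)^{d/2}\|f\|_p\qquad\text{for all }0<p<q<\infty.
\end{equation}
The order $\sqrt d$ in \eqref{small} is optimal. The number $2q/p-1$ in \eqref{moment} cannot be lowered, even if one allows an additional factor depending on $p$ and $q$.
\end{theorem}

In particular $\|f\|_2\le3^{d/2}\|f\|_1$, and for $p=2$ we recover the hypercontractive bound. We make no claim about the discrete cube.

Since the constants do not involve $n$, the result passes to infinite dimensions (see Section \ref{secwiener} for the definitions).

\begin{theorem}\label{main}
Inequalities \eqref{small} and \eqref{moment} hold for every nonzero polynomial of degree at most $d$ on an abstract Wiener space.
\end{theorem}

Our starting point is the work of Cesaroni, Novaga and Valdinoci \cite{CNV} on De Giorgi's conjecture for the Ornstein-Uhlenbeck operator. They observe that the derivatives of a solution are eigenfunctions of the linearized operator with eigenvalue $-1$. Under a monotonicity assumption there is room for only one such derivative, and the solution is one-dimensional, whatever the dimension. We apply this mechanism to an auxiliary variational problem, where minimality takes the place of monotonicity. The outcome is the following principle.

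\begin{theorem}\label{needle}
Let $g,h:\R^n\to\R$ be continuous functions of polynomial growth, with $\int g\,d\gamma>0$ and $\int h\,d\gamma>0$. Then there exist $m,a\in\R^n$, with $|a|\le1$, such that
\[
\int_\R g(m+ta)\,d\gamma_1(t)>0\qquad\text{and}\qquad\int_\R h(m+ta)\,d\gamma_1(t)>0,
\]
where $\gamma_1$ is the standard Gaussian measure on $\R$.
\end{theorem}

This statement resembles the localization lemma of Lov\'asz and Simonovits \cite{LS}, on which \cite{CW,NSV} rely (see \cite{FG} for a variational proof). That lemma produces a Gaussian on a segment multiplied by a log-concave factor. After rescaling, such a density can be exponential, and this is the source of the factor $d$ in \eqref{cw}. In Theorem \ref{needle} the measure on the line is exactly Gaussian.

Closely related decompositions have been obtained from Eldan's stochastic localization \cite{E}, by Klartag \cite{K} for complex Gaussian measures and by Eldan, Koehler and Zeitouni \cite{EKZ} for Ising models. The latter authors reach rank one while keeping one integral fixed, and Theorem \ref{needle} may be viewed as a deterministic Gaussian counterpart of their construction. The instability of translations has also been used for self-shrinkers \cite{CM} and in Gaussian isoperimetric and partition problems \cite{MR,BBJ,HT,MN}.

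Theorem \ref{needle} also applies to problems of higher order, where symmetrization fails. For an open set $\Omega\subset\R^n$, consider the first eigenvalue of the Gaussian clamped plate,
\[
\Gamma(\Omega):=\inf\left\{\frac{\int(\Delta u-\langle x,\nabla u\rangle)^2\,d\gamma}{\int u^2\,d\gamma}:\ u\in C_c^\infty(\Omega),\ u\not\equiv0\right\}.
\]
Rayleigh's conjecture for the Euclidean plate was proved in dimensions two and three in \cite{N,AB}. Its Gaussian analog asks whether half-spaces minimize $\Gamma$ among sets of given measure. It was studied by Chasman and Langford \cite{CL}, who obtained the inequality up to a multiplicative constant, numerically at least $0.91$. In Section \ref{secplate} we prove it with constant one.

\begin{theorem}\label{plate}
Let $\Omega\subset\R^n$ be open, with $0<\gamma(\Omega)<1$, and let $\Omega^\star$ be a half-space with $\gamma(\Omega^\star)=\gamma(\Omega)$. Then $\Gamma(\Omega)\ge\Gamma(\Omega^\star)$.
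\end{theorem}

\section{Notation}

\subsection{The Gauss space}

We write $\varphi(t)=(2\pi)^{-1/2}e^{-t^2/2}$ for the density of $\gamma_1$, and $\gamma=\gamma_1^{\otimes n}$. For $0<p<\infty$ we set $\|f\|_p=(\int|f|^p\,d\gamma)^{1/p}$. A function $g$ has \emph{polynomial growth} if $|g(x)|\le C(1+|x|)^k$ for some $C,k\ge0$. The Ornstein-Uhlenbeck operator is $\Dg=\Delta-\langle x,\nabla\rangle$. The length $|\cdot|$ of a matrix is its Hilbert-Schmidt norm.

The space of real polynomials on $\R^n$ of degree at most $d$ is denoted by $\Pd(\R^n)$. The Hermite polynomials $H_k$ satisfy
\begin{equation}\label{hermite}
\sum_{k\ge0}\frac{t^k}{k!}H_k(y)=e^{ty-t^2/2},\qquad
\sum_{k\ge0}\frac{\rho^k}{k!}H_k(y)^2=\frac{1}{\sqrt{1-\rho^2}}\,\exp\Big(\frac{\rho y^2}{1+\rho}\Big)
\end{equation}
for $t,y\in\R$ and $0<\rho<1$. The second identity is Mehler's formula on the diagonal.

\subsection{Polynomials on the Wiener space}\label{secwiener}

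Let $X$ be a separable Banach space with a nondegenerate centered Gaussian measure, still denoted by $\gamma$. A \emph{cylindrical polynomial} of degree at most $d$ is a function $P(x_1^*(x),\dots,x_n^*(x))$, with $P\in\Pd(\R^n)$ and $x_j^*\in X^*$. One can always take the $x_j^*$ orthonormal in $L^2(\gamma)$, and their joint law is then the standard Gaussian measure on $\R^n$. A \emph{polynomial of degree at most $d$} on $X$ is a limit in $L^2(\gamma)$ of such functions, that is, an element of the sum of the Wiener chaoses of orders $0,\dots,d$ (see \cite{J}).

\section{Proof of Theorems \ref{mainfinite} and \ref{main}}

\subsection{The second variation along translations}

Fix a unit vector $\xi\in\R^n$. For $|t|<1$ we define
\[
\Phi_t(x):=x+t\xi+\big(\sqrt{1-t^2}-1\big)\langle x,\xi\rangle\,\xi .
\]
This is the translation by $t\xi$, corrected at second order by a contraction in the same direction.

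\begin{lemma}\label{variation}
Let $G:\R^n\to\R$ be continuous and of polynomial growth. Then, as $t\to0$,
\begin{equation}\label{potential}
\int G\circ\Phi_t\,d\gamma=\int G\,d\gamma+t\int G\,\langle x,\xi\rangle\,d\gamma+O(|t|^3).
\end{equation}
If $u\in C^1(\R^n,\R^N)$ and $|\nabla u|$ has polynomial growth, then
\begin{equation}\label{dirichlet}
\int|\nabla(u\circ\Phi_t)|^2\,d\gamma=\int|\nabla u|^2\big(1+t\langle x,\xi\rangle\big)\,d\gamma-t^2\int|\partial_\xi u|^2\,d\gamma+O(|t|^3).
\end{equation}
\end{lemma}

\begin{proof}
Let $y=\langle x,\xi\rangle$. The map $\Phi_t$ acts only on this variable, and turns its law into the Gaussian of mean $t$ and variance $1-t^2$. Hence the image of $\gamma$ under $\Phi_t$ has density
\[
\varrho(t,y)=\frac{1}{\sqrt{1-t^2}}\,\exp\Big(\frac12-\frac{(1-ty)^2}{2(1-t^2)}\Big)
\]
with respect to $\gamma$. For fixed $y$ we have $\log\varrho=ty-t^2y^2/2+O(|t|^3)$, so that, at $t=0$,
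\[
\varrho=1,\qquad\partial_t\varrho=y,\qquad\partial_t^2\varrho=0 .
\]
For $|t|\le1/2$ we have $\varrho\le2$, and the first three derivatives of $\log\varrho$ in $t$ are bounded by $C(1+|y|)^2$. Therefore $|\partial_t^3\varrho|\le C(1+|y|)^6$, and \eqref{potential} follows from Taylor's formula.

By the chain rule,
\[
|\nabla(u\circ\Phi_t)|^2=\big(|\nabla u|^2-t^2|\partial_\xi u|^2\big)\circ\Phi_t .
\]
Applying \eqref{potential} to the two terms, we get \eqref{dirichlet}.
\end{proof}

\begin{remark}
The curve $u\circ\Phi_t$ has initial velocity $\partial_\xi u$. Thus, at a critical point of $\int\big(\frac12|\nabla u|^2+F(u)\big)d\gamma$, Lemma \ref{variation} says that the second variation in the direction $\partial_\xi u$ equals $-\int|\partial_\xi u|^2d\gamma$. This is the eigenvalue $-1$ of \cite[Section 3.1]{CNV}. The contraction included in $\Phi_t$ allows us to use this fact without an Euler-Lagrange equation.
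\end{remark}

\subsection{A symmetry result for minimizers}

Let $\mathcal A$ be the set of affine maps $u(x)=m+Ax$ of $\R^n$ into itself, such that $A$ has operator norm at most $1$. Given $\tau>0$ and two continuous functions $g,h$ of polynomial growth, we consider on $\mathcal A$ the energy
\[
\mathcal E(u):=\tau\int|\nabla u|^2\,d\gamma-\min\Big\{\int g(u)\,d\gamma,\ \int h(u)\,d\gamma\Big\}.
\]
Every nonzero derivative of $u$ lowers $\mathcal E$ at second order, and the minimum of two integrals can obstruct only one direction.

\begin{proposition}\label{symmetry}
Every minimizer $u$ of $\mathcal E$ in $\mathcal A$ is one-dimensional. More precisely, $u(x)=m+\langle\omega,x\rangle\,a$ for some $m,a,\omega\in\R^n$, with $|\omega|=1$ and $|a|\le1$.
\end{proposition}

\begin{proof}
Write $u(x)=m+Ax$, and set
\[
b_g:=\int g(u(x))\,x\,d\gamma,\qquad b_h:=\int h(u(x))\,x\,d\gamma .
\]
Let $\xi$ be a unit vector orthogonal to $b_g-b_h$. Changing its sign if necessary, we may assume that $\beta:=\langle b_g,\xi\rangle=\langle b_h,\xi\rangle\ge0$.

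Since $\Phi_t$ is affine and $1$-Lipschitz, we have $u\circ\Phi_t\in\mathcal A$. We apply \eqref{potential} to $g\circ u$ and to $h\circ u$. We also apply \eqref{dirichlet}, where the term of first order vanishes because $|\nabla u|$ is constant. For small $t>0$ this gives
\[
0\le\mathcal E(u\circ\Phi_t)-\mathcal E(u)=-\beta t-\tau t^2|A\xi|^2+O(t^3).
\]
It follows that $A\xi=0$. So the kernel of $A$ has codimension at most one, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{needle}]
Let $k$ be such that $|g|\le C(1+|x|)^k$. We may replace $g$ with the smaller function $g-\delta(1+|x|)^{k+1}$, whose integral is still positive if $\delta>0$ is small. Hence we may assume that $g(x)\le C-c|x|$ for some $c>0$.

For $u(x)=m+Ax$, Jensen's inequality then gives $\int g(u)\,d\gamma\le C-c|m|$, and so $\mathcal E(u)\ge c|m|-C$. Moreover $\mathcal E$ is continuous in $(m,A)$ by dominated convergence. Thus it has a minimizer $u$ in $\mathcal A$.

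Choose $\tau$ so small that the identity map has negative energy. Then $\mathcal E(u)<0$, so both $\int g(u)\,d\gamma$ and $\int h(u)\,d\gamma$ are positive. We conclude by Proposition \ref{symmetry}, since $\langle\omega,x\rangle$ has law $\gamma_1$.
\end{proof}

\subsection{Polynomials of one variable}

We begin with the small ball estimate, which on the line follows by factorization.

\begin{lemma}\label{smallone}
Inequality \eqref{small} holds for $n=1$.
\end{lemma}

\begin{proof}
For $z\in\C$ let $\sigma(z):=\sqrt{1+|z|^2}$, and write
\[
f(x)=c\prod_{j=1}^k\frac{x-z_j}{\sigma(z_j)},\qquad 0\le k\le d .
\]
Since $|x-z|\le\sigma(x)\sigma(z)$, we have $|f|^2\le|c|^2(1+x^2)^d$. Also $\int x^{2d}\,d\gamma_1=(2d-1)!!\le d^d$, by the arithmetic-geometric mean inequality. Hence Minkowski's inequality gives
\begin{equation}\label{upper}
\|f\|_2\le|c|\,(d+1)^{d/2}.
\end{equation}

We claim that
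\begin{equation}\label{onefactor}
\gamma_1\big(\{x:\ |x-z|\le t\,\sigma(z)\}\big)\le2t\qquad\text{for all }z\in\C,\ t>0 .
\end{equation}
We may assume that $t<1/2$. Let $x_0=\operatorname{Re}z$. The set in \eqref{onefactor} is contained in the interval $|x-x_0|\le t\sigma(x_0)$. On this interval $\sigma(x)\ge\sigma(x_0)/2$, because $\sigma$ is $1$-Lipschitz. Since $\sigma(x)\varphi(x)\le(2\pi)^{-1/2}$, the interval has measure at most $4t/\sqrt{2\pi}\le2t$, as claimed.

Let now $E=\{|f|\le\eps\|f\|_2\}$ and $\delta=\gamma_1(E)$, which we may assume positive. By \eqref{onefactor}, the increasing rearrangement of $|x-z|/\sigma(z)$ at the point $s\in(0,1)$ is at least $s/2$. Therefore
\[
\frac1\delta\int_E\log\frac{|x-z|}{\sigma(z)}\,d\gamma_1\ge\frac1\delta\int_0^\delta\log\frac s2\,ds=\log\frac{\delta}{2e}.
\]
Summing over the roots, and using $k\le d$ and $\delta<2e$, we obtain
\[
\log\big(\eps\|f\|_2\big)\ge\frac1\delta\int_E\log|f|\,d\gamma_1\ge\log|c|+d\log\frac{\delta}{2e}.
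\]
Together with \eqref{upper}, this gives $\delta\le2e\sqrt{d+1}\,\eps^{1/d}$.
\end{proof}

For the moments we only need the exponential rate. We use the Bernstein-Walsh argument with a quadratic external field, which is classical in the theory of weighted polynomials (see \cite{MS}).

\begin{lemma}\label{momentone}
Let $0<p<q<\infty$ and $\kappa>\sqrt{2q/p-1}$. There exists $C=C(p,q,\kappa)$ such that $\|f\|_q\le C\kappa^d\|f\|_p$ for all $d\ge1$ and all $f\in\Pd(\R)$.
\end{lemma}

\begin{proof}
Assume that $\|f\|_p=1$, and fix $r>1$ and $q'>q$. Let $R:=\sqrt{2pd}$ and $z=z(\zeta):=\frac R2(\zeta+\zeta^{-1})$, so that
\begin{equation}\label{jouk}
\frac{z^2}{2p}=\frac d4\big(\zeta^2+2+\zeta^{-2}\big).
\end{equation}
The function
\[
\Psi(\zeta):=\zeta^{-d}f(z(\zeta))\exp\Big(-\frac d2\big(1+\zeta^{-2}\big)\Big)
\]
is an entire function of $1/\zeta$. By \eqref{jouk},
\begin{equation}\label{psif}
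f(z)\,e^{-z^2/(2p)}=\Psi(\zeta)\,\zeta^d\exp\Big(\frac d4\big(\zeta^{-2}-\zeta^2\big)\Big).
\end{equation}
In particular, for $\zeta=e^{i\theta}$ and $x=R\cos\theta$ we have $|\Psi(\zeta)|=|f(x)|e^{-x^2/(2p)}$.

\smallskip
\emph{Step 1: a bound for $\Psi$.} Changing variables, we get
\[
\int_0^{2\pi}|\Psi(e^{i\theta})|^p\,|\sin\theta|\,d\theta=\frac2R\int_{-R}^R|f|^pe^{-x^2/2}\,dx\le\frac{2\sqrt{2\pi}}{R}\le2\sqrt{\frac\pi p}.
\]
Since $|\sin\theta|^{-1/2}$ is integrable, H\"older's inequality bounds $\int_0^{2\pi}|\Psi(e^{i\theta})|^{p/3}d\theta$ in terms of $p$ only. The function $|\Psi|^{p/3}$ is subharmonic in $1/\zeta$, so Poisson's inequality yields $|\Psi|\le C_1(p,r)$ on the circle $|\zeta|=r$.

The image of this circle under $z(\zeta)$ is an ellipse surrounding $[-R,R]$. By \eqref{psif}, on this ellipse the entire function $f(z)e^{-z^2/(2p)}$ is bounded by
\[
M:=C_1\,\eta^d,\qquad\text{where }\eta:=r\exp\Big(\frac{r^2-r^{-2}}4\Big).
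\]
By the maximum principle, the same bound holds on $[-R,R]$. Hence $|\Psi|\le M$ on the unit circle and, by the maximum principle again, for all $|\zeta|\ge1$.

\smallskip
\emph{Step 2: a pointwise bound for $f$.} For $y\ge1$ let
\[
\psi(y):=\log y+1+\frac1y-\frac{p}{2q'}\,\frac{(y+1)^2}{y}.
\]
A real $x$ with $|x|\ge R$ equals $z(\zeta)$ for some real $\zeta$ with $|\zeta|\ge1$. Then Step 1 and \eqref{jouk} give
\[
|f(x)|\,e^{-x^2/(2q')}\le M\,e^{d\,\psi(\zeta^2)/2}.
\]
If instead $|x|\le R$, then
\[
|f(x)|\,e^{-x^2/(2q')}\le M\exp\Big(\frac{R^2}{2p}-\frac{R^2}{2q'}\Big)=M\,e^{d\,\psi(1)/2}.
\]
Since
\[
\psi'(y)=\frac{y-1}{y^2}\Big(1-\frac{p\,(y+1)}{2q'}\Big),
\]
the maximum of $\psi$ on $[1,\infty)$ is attained at $y_0=2q'/p-1$, and $\psi(y_0)=\log y_0$. Thus
\[
|f(x)|\le M\,y_0^{d/2}\,e^{x^2/(2q')}\qquad\text{for all }x\in\R .
\]
Integrating, we find
\[
\|f\|_q\le C_1\Big(1-\frac q{q'}\Big)^{-1/(2q)}\big(\eta\sqrt{y_0}\big)^d .
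\]
It remains to choose $r$ close to $1$ and $q'$ close to $q$, so that $\eta\sqrt{y_0}\le\kappa$.
\end{proof}

Rescaled Hermite polynomials show that this rate cannot be improved.

\begin{lemma}\label{sharp}
Let $0<p<q<\infty$ and $C,\kappa>0$. If $\|f\|_q\le C\kappa^d\|f\|_p$ for all $d\ge1$ and all $f\in\Pd(\R)$, then $\kappa^2\ge2q/p-1$.
\end{lemma}

\begin{proof}
Let $f_k(x):=H_k(\sqrt{2/p}\,x)$, and fix $\rho\in(0,1)$. We denote by $C'$ constants independent of $k$ and $t$. The second identity in \eqref{hermite} gives
\[
|f_k(x)|^p\le C'\big(\rho^{-k}k!\big)^{p/2}\exp\Big(\frac{\rho x^2}{1+\rho}\Big).
\]
As $\rho/(1+\rho)<1/2$, we get $\|f_k\|_p\le C'\rho^{-k/2}\sqrt{k!}$. We now use the assumption and the inequality $s^k/\sqrt{k!}\le e^{s^2/2}$. For $t>0$ and $k\ge0$ they yield
\[
\Big\|\frac{t^k}{k!}f_k\Big\|_q\le C'\rho^{k/2}\,\frac{(\kappa t/\rho)^k}{\sqrt{k!}}\le C'\rho^{k/2}\exp\Big(\frac{\kappa^2t^2}{2\rho^2}\Big).
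\]
Since $\|\cdot\|_q^{\min\{1,q\}}$ is subadditive, we can sum over $k$. By the first identity in \eqref{hermite},
\[
\exp\Big(\Big(\frac{2q}p-1\Big)\frac{t^2}2\Big)=\big\|e^{t\sqrt{2/p}\,x-t^2/2}\big\|_q\le C'\exp\Big(\frac{\kappa^2t^2}{2\rho^2}\Big).
\]
We conclude by letting $t\to\infty$ and then $\rho\to1$.
\end{proof}

\subsection{Proof of Theorem \ref{mainfinite}}

We use that, if $f\in\Pd(\R^n)$ and $m,a\in\R^n$, then $P(t):=f(m+ta)$ belongs to $\Pd(\R)$.

\smallskip
\emph{Proof of \eqref{small}.} Let $\|f\|_2=1$ and $L:=2e\sqrt{d+1}$, and suppose that \eqref{small} fails for some $\eps$. Then there exist $\eps'>\eps$ and $c\in(0,1)$ such that
\[
\gamma\big(\{|f|\le\eps\}\big)>\delta:=L\,(\eps'/c)^{1/d}.
\]
Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $[-\eps,\eps]$ and to $0$ outside $[-\eps',\eps']$. We apply Theorem \ref{needle} to $g=\chi(f)-\delta$ and $h=f^2-c^2$. We obtain $P\in\Pd(\R)$ with
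\[
\gamma_1\big(\{|P|\le\eps'\}\big)>\delta\qquad\text{and}\qquad\|P\|_2>c .
\]
Hence $\gamma_1(\{|P|\le(\eps'/c)\|P\|_2\})>L(\eps'/c)^{1/d}$, against Lemma \ref{smallone}.

\smallskip
\emph{Proof of \eqref{moment}.} We first show that, for each $d$ and each $K>0$,
\begin{equation}\label{transfer}
\|P\|_q\le K\|P\|_p\ \text{ on }\Pd(\R)\qquad\Longrightarrow\qquad\|f\|_q\le K\|f\|_p\ \text{ on }\Pd(\R^n).
\end{equation}
Otherwise, there are $f\in\Pd(\R^n)$ and $c>0$ with $\|f\|_p<c$ and $\|f\|_q>Kc$. Theorem \ref{needle}, applied to $g=c^p-|f|^p$ and $h=|f|^q-(Kc)^q$, gives $P\in\Pd(\R)$ with $\|P\|_p<c$ and $\|P\|_q>Kc$. This is a contradiction.

Let now $\kappa>\sqrt{2q/p-1}$. By \eqref{transfer}, Lemma \ref{momentone} holds in every dimension with the same constant $C$. Given $f\in\Pd(\R^n)$, we apply it to the polynomial $f(x^1)\cdots f(x^N)$ on $(\R^n)^N$, which has degree at most $Nd$. We get
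\[
\|f\|_q^N\le C\,\kappa^{Nd}\,\|f\|_p^N .
\]
Taking $N$-th roots, and letting first $N\to\infty$ and then $\kappa\to\sqrt{2q/p-1}$, we obtain \eqref{moment}.

\smallskip
\emph{Optimality.} For \eqref{moment} this is Lemma \ref{sharp}. For \eqref{small}, take $f=x_1^d$, so that $\|f\|_2^2=(2d-1)!!\ge d!\ge(d/e)^d$. Then
\[
\gamma\big(\{|f|\le\eps\|f\|_2\}\big)\ge\gamma_1\big(\{|t|\le\sqrt{d/e}\;\eps^{1/d}\}\big)\ge c\,\min\big\{1,\sqrt d\,\eps^{1/d}\big\}
\]
for an absolute constant $c>0$. \qed

\begin{remark}
By \eqref{transfer}, for each fixed degree the best constant in the comparison of $\|f\|_q$ with $\|f\|_p$ is the same in all dimensions, and is attained by a polynomial of one variable.
\end{remark}

\subsection{Proof of Theorem \ref{main}}

Let $f_k$ be cylindrical polynomials of degree at most $d$, converging to $f\ne0$ in $L^2(\gamma)$ and almost everywhere. Applying \eqref{moment} to $f_k-f_j$, we see that $f_k\to f$ in $L^r(\gamma)$ for every $r<\infty$. Hence \eqref{moment} passes to the limit. For $\eps'>\eps$, Fatou's lemma gives
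\[
\gamma\big(\{|f|\le\eps\|f\|_2\}\big)\le\liminf_{k\to\infty}\gamma\big(\{|f_k|\le\eps'\|f_k\|_2\}\big)\le2e\sqrt{d+1}\,(\eps')^{1/d},
\]
and \eqref{small} follows as $\eps'\to\eps$. \qed

\section{Clamped plates}\label{secplate}

The commutation rule $\partial_i\Dg u=\Dg\partial_iu-\partial_iu$ and two integrations by parts give
\begin{equation}\label{bochner}
\int(\Dg u)^2\,d\gamma=\int\big(|\nabla^2u|^2+|\nabla u|^2\big)\,d\gamma\qquad\text{for }u\in C_c^\infty(\R^n).
\end{equation}
In this form the energy density does not increase under restriction to a line, so that Theorem \ref{needle} can be used.

For $v\in(0,1)$, let $\ell=\ell(v)$ be defined by $\gamma_1((\ell,\infty))=v$. We set
\[
\mathcal I(v):=\varphi(\ell),\qquad\Lambda(v):=\Gamma((\ell,\infty)),
\]
where $\Gamma$ is computed in dimension one. By inclusion, $\Lambda$ is nonincreasing.

The obstacle to symmetrization is that the first eigenfunction may change sign. On an interval this does not happen, and the classical argument of Szeg\H{o} \cite{S} and Talenti \cite{T} applies. We include the details.

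\begin{proposition}\label{interval}
For every bounded interval $I=(\alpha,\beta)$ we have $\Gamma(I)\ge\Lambda(\gamma_1(I))$.
\end{proposition}

\begin{proof}
\emph{Step 1: the shape of the eigenfunction.} For $F\in L^2(I)$, let $SF\in H_0^2(I)$ be the solution of $\Dg^2u=F$. The operator $S$ is compact, self-adjoint and positive definite on $L^2(I,\gamma_1)$, and its norm is $1/\Gamma(I)$.

Let $F\ge0$ be continuous on $\overline I$ and not identically zero on any subinterval, and let $u=SF$. We claim that there is $c\in I$ such that
\begin{equation}\label{unimodal}
u'>0\ \text{ in }(\alpha,c),\qquad u'<0\ \text{ in }(c,\beta).
\end{equation}
In the variable $y=\int_0^x dt/\varphi(t)$ we have $\Dg=\varphi^{-2}\partial_y^2$. Hence $w:=\Dg u$ is strictly convex in $y$, and $u_{yy}$ has the sign of $w$. Both $u$ and $u_y$ vanish at the endpoints. By Rolle's theorem, $u_y$ vanishes at some $c\in I$, and $w$ has a zero in $I$ on each side of $c$. By strict convexity $w$ has no other zeros, and its signs are $+,-,+$. Thus $u_y$ increases from $0$, then decreases, and then increases to $0$. This proves \eqref{unimodal}, and in particular $u>0$ in $I$.

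By density, $S$ preserves nonnegativity. Therefore replacing $F$ with $|F|$ does not decrease $\int F\,SF\,d\gamma_1$, and there is a first eigenfunction $u\ge0$. It is analytic and equals $S(\Gamma(I)u)$, so it satisfies \eqref{unimodal}.

\smallskip
\emph{Step 2: rearrangement.} Let $v=\gamma_1(I)$ and $f=-\Dg u$. The function $f$ is bounded and $\int_If\,d\gamma_1=0$. Let $f^*$ be the nonincreasing function on $(0,v)$ equimeasurable with $f$, and set $\Theta(s):=\int_0^sf^*$. Then $\Theta$ is concave and vanishes at $0$ and at $v$, so that $0\le\Theta(s)\le Cs$.

For $0<\lambda<\max u$, the set $\{u>\lambda\}$ is an interval $(x_1,x_2)$. Its measure $s=s(\lambda)$ satisfies
\[
-s'(\lambda)=\sum_{j=1}^2\frac{\varphi(x_j)}{|u'(x_j)|},\qquad
\Theta(s)\ge\int_{x_1}^{x_2}f\,d\gamma_1=\sum_{j=1}^2\varphi(x_j)\,|u'(x_j)| .
\]
The Cauchy-Schwarz inequality and the Gaussian isoperimetric inequality on the line give
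\[
-s'(\lambda)\,\Theta(s)\ge\big(\varphi(x_1)+\varphi(x_2)\big)^2\ge\mathcal I(s)^2 .
\]
The inverse of $s(\lambda)$ is the decreasing rearrangement $u^*$ of $u$, which vanishes at $v$. Hence
\[
0\le u^*(s)\le V(s):=\int_s^v\frac{\Theta(r)}{\mathcal I(r)^2}\,dr .
\]

For $x\ge\ell(v)$ let $s_x:=\gamma_1((x,\infty))$ and $U(x):=V(s_x)$. Then
\[
U'(x)=\frac{\Theta(s_x)}{\varphi(x)},\qquad\Dg U(x)=-f^*(s_x),
\]
and $U=U'=0$ at $x=\ell(v)$. Since $s_x\le\varphi(x)/x$ for $x>0$, both $U'$ and $U''=xU'-f^*(s_x)$ are bounded. By translation, truncation and mollification, $U$ is therefore a limit in $W^{2,2}(\gamma_1)$ of functions in $C_c^\infty((\ell(v),\infty))$. Recalling \eqref{bochner}, we conclude that
\[
\Lambda(v)\le\frac{\int_0^v(f^*)^2\,ds}{\int_0^vV^2\,ds}\le\frac{\int_If^2\,d\gamma_1}{\int_Iu^2\,d\gamma_1}=\Gamma(I).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{plate}]
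Let $v=\gamma(\Omega)$. Multiplying one-dimensional test functions by large cutoffs in the other variables, we see that $\Gamma(\Omega^\star)\le\Lambda(v)$. So it is enough to prove that $\Gamma(\Omega)\ge\Lambda(v)$.

Suppose not. By \eqref{bochner}, there is $u\in C_c^\infty(\Omega)$ such that
\[
h:=\Lambda(v)\,u^2-|\nabla^2u|^2-|\nabla u|^2
\]
has positive integral. Choose a continuous function $\chi$ with compact support in $\Omega$, such that $0\le\chi\le1$ and $\chi=1$ on an open set $O$ containing the support of $u$. Then $g:=v-\chi$ also has positive integral.

Let $m,a$ be given by Theorem \ref{needle}, and set
\[
w(t):=u(m+ta),\qquad J:=\{t\in\R:\ m+ta\in O\}.
\]
The inequality for $g$ gives $\gamma_1(J)<v$. Since $|a|\le1$, the inequality for $h$ gives
\begin{equation}\label{contra}
\int_\R\big((w'')^2+(w')^2\big)\,d\gamma_1<\Lambda(v)\int_\R w^2\,d\gamma_1 .
\end{equation}
In particular $J$ is neither empty nor the whole line, so that $a\ne0$. Thus $J$ is a bounded open set and $w\in C_c^\infty(J)$.

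The strict inequality \eqref{contra} must then hold, with integrals over $I$, on some connected component $I$ of $J$. By \eqref{bochner} and the monotonicity of $\Lambda$,
\[
\Gamma(I)<\Lambda(v)\le\Lambda(\gamma_1(I)),
\]
which contradicts Proposition \ref{interval}.
\end{proof}

\end{document}
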